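\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Multiplicative recurrence of shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the shifted primes contain arbitrarily large multiplicative difference sets: for every $k$ and every integer $b\neq0$, there are integers $x_0<\cdots<x_k$ such that $x_j/x_i-b$ is prime for all $i<j$. In particular, every non-trivial shift of the primes is a set of multiplicative recurrence, and every finite coloring of the primes has a monochromatic solution of $(p-1)(q-1)=r-1$ in distinct primes. We also determine all pairs $(a,b)$ for which the numbers $ap+b$ form a set of multiplicative recurrence. The proof combines a recent bilinear estimate of Hughes with a random construction of sparse graphs on the integers.
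\end{abstract}

\maketitle

\section{Introduction}

\textit{Multiplicative recurrence} asks which ratios must occur between elements of a multiplicatively large set. The subject goes back to Bergelson \cite{Ber} and underlies the work of Frantzikinakis--Host \cite{FH} and Frantzikinakis--Klurman--Moreira \cite{FKM} on quadratic equations. Donoso, Le, Moreira, and Sun \cite{DLMS} began a systematic study, and showed that $a\N+b$ is recurrent precisely when $a$ divides $b(b-1)$. Leung \cite{Leu} recently gave a criterion in terms of means of multiplicative functions. It covers regular irrational nil-Bohr sets and the sparse sets $\{\lfloor n^c\rfloor:n\in\N\}$ with $1<c<6/5$.

\begin{definition}[Set of multiplicative recurrence]
A \textit{multiplicative system} is a probability space with measure $\mu$, together with measure-preserving maps $(T_n)_{n\in\N}$ satisfying $T_1=\mathrm{id}$ and $T_{mn}=T_mT_n$. A set $R\subseteq\N$ is \textit{multiplicatively recurrent} if, in every such system, each set $B$ of positive measure satisfies $\mu(B\cap T_n^{-1}B)>0$ for some $n\in R\setminus\{1\}$.
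\end{definition}

Let $\PP$ be the set of primes. By S\'ark\"ozy's theorem \cite{Sar}, the sets $\PP\pm1$ are recurrent for additive actions. We are concerned with the multiplicative counterpart of this fact (compare the questions in \cite{DLMS}). It involves the parity problem of sieve theory, since it implies that $p\pm1$ has an even number of prime factors infinitely often. That barrier was overcome only in 2026, in manuscripts of OpenAI \cite{OAI} and in subsequent work of L\"u--Wang--Wu \cite{LWW} and Hughes \cite{Hug} on multiplicative functions at shifted primes.

We obtain recurrence from a much stronger structural property. Finding complete graphs of ratios is the approach used for $n/(n+1)$ in \cite{DLMS}, where such graphs come from an elementary construction of the kind introduced by Heath-Brown \cite{HB}.

\begin{definition}[Multiplicative difference set]
A \textit{multiplicative difference set of order $k$} is a set of the form $\{x_j/x_i:0\leq i<j\leq k\}$, where $x_0<\cdots<x_k$ are positive integers.
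\end{definition}

For $a\in\N$ and $b\in\Z$, we put
\begin{align*}
 R_{a,b}:=\{ap+b:p\in\PP\}\cap\N.
\end{align*}

\begin{definition}[Admissible pair]
The pair $(a,b)$ is \textit{admissible} if
\begin{align*}
 b\neq0,\qquad a\mid b(b-1),\qquad \gcd\bigl(a,\,b(b-1)/a\bigr)=1.
\end{align*}
\end{definition}

Every pair $(1,b)$ with $b\neq0$ is admissible. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(a,b)$ be admissible. For every $k\in\N$, there exist positive integers $x_0<\cdots<x_k$ such that
\begin{align*}
 x_j/x_i\in R_{a,b}\qquad(0\leq i<j\leq k).
\end{align*}
These ratios may be taken to be distinct and larger than any prescribed bound.
\end{theorem}

For instance, there are arbitrarily large integers $n_1,\ldots,n_k$ at which the $\binom{k+1}2$ polynomials
\begin{align*}
 n_in_{i+1}\cdots n_j+1\qquad(1\leq i\leq j\leq k)
\end{align*}
are simultaneously prime. The same statement with sums in place of products belongs to the theory of linear equations in primes of Balog \cite{Bal} and Green--Tao \cite{GT}. The shifted primes were recently shown to contain long geometric progressions \cite{GP}. That pattern is invariant under dilation and does not force a particular parity of the number of prime factors, whereas ours does already for $k=2$.

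Theorem~\ref{thm:main} leads to a complete classification.

\begin{theorem}\label{thm:rec}
The set $R_{a,b}$ is multiplicatively recurrent if and only if $(a,b)$ is admissible. In particular, $(\PP+b)\cap\N$ is multiplicatively recurrent for every $b\neq0$.
\end{theorem}

By contrast, $\PP+b$ is additively recurrent only for $b=\pm1$. The recurrence in Theorem~\ref{thm:rec} holds with the optimal Khintchine-type bound, and one finite set of primes serves for all systems.

\begin{corollary}\label{cor:khin}
Let $(a,b)$ be admissible, let $k\in\N$, and let $\varepsilon>0$. There is a finite set $S\subseteq R_{a,b}\setminus\{1\}$ with the following property. For every multiplicative system and every measurable set $B$, there exist $n_1<\cdots<n_k$ in $S$ such that $n_j/n_i\in S$ for $i<j$ and
\begin{align*}
 \mu(B\cap T_{n_1}^{-1}B\cap\cdots\cap T_{n_k}^{-1}B)\geq\mu(B)^{k+1}-\varepsilon.
\end{align*}
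\end{corollary}

The next consequence contains a multiplicative Schur theorem inside the shifted primes.

\begin{corollary}\label{cor:colour}
Let $(a,b)$ be admissible and let $k\in\N$. For every finite coloring of $\N$, there exist $n_1,\ldots,n_k\geq2$ such that the products $n_i\cdots n_j$ with $i\leq j$ are distinct, lie in $R_{a,b}$, and have the same color. In particular, every finite coloring of $\PP$ admits distinct primes $p,q,r$ of one color with $(p-1)(q-1)=r-1$.
\end{corollary}

Write $\M$ for the set of completely multiplicative functions of modulus one. We also obtain a uniform simultaneous approximation.

\begin{corollary}\label{cor:approx}
Let $(a,b)$ be admissible, let $r\in\N$, and let $\varepsilon>0$. There exists $N_0$ such that, for all $f_1,\ldots,f_r\in\M$, some $n\in R_{a,b}$ with $1<n\leq N_0$ satisfies
\begin{align*}
 \max_{1\leq j\leq r}|f_j(n)-1|<\varepsilon.
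\end{align*}
\end{corollary}

The parity-sensitive input is an estimate of Hughes \cite{Hug}, whose proof follows the determinant method of \cite{OAI,LWW}. We state it in Lemma~\ref{lem:hughes}. It is the only result from an unrefereed preprint that our proofs use. Hughes reports that the case $a=1$ has been formally verified, assuming standard theorems. The estimate concerns shifted primes $p_1\cdots p_Kh$, weighted by a product of functions of the small primes $p_i$ and an arbitrary function of $h$.

Three further steps are needed. First, an argument with commuting projections reduces the $K$ primes to a single one. Second, an exchangeability argument, in the spirit of the Tur\'an--Kubilius inequality, yields a bilinear estimate for products $hgv$ whose coefficients are arbitrary functions of $(h,g)$ and of $(h,v)$. Third, we construct a random graph of ratios to which both this estimate and the relative counting lemma of Conlon--Fox--Zhao \cite{CFZ} apply.

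Section~\ref{sec:rec} derives Theorem~\ref{thm:rec} and the corollaries. Section~\ref{sec:main} reduces Theorem~\ref{thm:main} to two propositions, which are proved in Sections~\ref{sec:sieve} and \ref{sec:box}. The last section describes what remains open.

\medskip
\noindent\textit{Notation.}
The letters $p$ and $\ell$ denote primes, and $v_\ell$ is the $\ell$-adic valuation. We write $\boldsymbol\mu$ for the M\"obius function, $\tau_r$ for the $r$-fold divisor function, and $\Lambda'(n):=1_{\PP}(n)\log n$. Also, we put
\begin{align*}
 \Lambda_z(n):=\prod_{\ell\leq z}\frac{\ell}{\ell-1}1_{\ell\nmid n}.
\end{align*}
The symbol $\E_u$ denotes expectation over $u$ with the other variables fixed. The \textit{cut norm} of a real function $F$ on a product of two finite probability spaces is
\begin{align*}
 \|F\|_\square:=\sup_{\alpha,\beta}|\E\, F(y_1,y_2)\alpha(y_1)\beta(y_2)|,
\end{align*}
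where $\alpha,\beta$ take values in $[-1,1]$. Two applications of the Cauchy--Schwarz inequality give
\begin{align}\label{eq:box}
 \|F\|_\square^4\leq\E\,F(y_1,y_2)F(y_1',y_2)F(y_1,y_2')F(y_1',y_2').
\end{align}

\section{Proof of Theorem~\ref{thm:rec} and the corollaries}\label{sec:rec}

Throughout this section we assume Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollaries~\ref{cor:khin}--\ref{cor:approx}]
Let $t$ be large, and choose $x_1<\cdots<x_t$ whose ratios $x_j/x_i$ with $i<j$ are distinct elements of $R_{a,b}$. Let $S$ be the set of these ratios. By H\"older's inequality, we have
\begin{align*}
 \int\Bigl(\frac1t\sum_{i\leq t}1_B\circ T_{x_i}\Bigr)^{k+1}d\mu\geq\mu(B)^{k+1}.
\end{align*}
On expanding the power, the terms with a repeated index contribute at most $(k+1)^2/t\leq\varepsilon$. Hence there are $i_0<\cdots<i_k$ such that $\bigcap_sT_{x_{i_s}}^{-1}B$ has measure at least $\mu(B)^{k+1}-\varepsilon$. Since $T_{x_{i_0}}$ preserves $\mu$, Corollary~\ref{cor:khin} follows with $n_s:=x_{i_s}/x_{i_0}$.

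For Corollary~\ref{cor:colour}, give the pair $i<j$ the color of $x_j/x_i$. Ramsey's theorem supplies a monochromatic complete graph on some $i_0<\cdots<i_k$, and we take $n_s:=x_{i_s}/x_{i_{s-1}}$. For Corollary~\ref{cor:approx}, the pigeonhole principle gives $i<i'$ with $|f_j(x_{i'})-f_j(x_i)|<\varepsilon$ for all $j$, and we take $n:=x_{i'}/x_i$.
\end{proof}

Since $b$ and $b-1$ are coprime, a pair with $b\neq0$ is admissible if and only if
\begin{align}\label{eq:local}
 v_\ell(a)\in\{v_\ell(b),v_\ell(b-1)\}\qquad\text{for every prime $\ell$.}
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
Sufficiency is the case $k=1$ of Corollary~\ref{cor:khin}. For necessity, it is enough to find a homomorphism from $(\N,\times)$ to a finite abelian group whose kernel misses $R_{a,b}\setminus\{1\}$. We then let $\N$ act by translations and take $B$ to be a single point.

If $b=0$, we use $\Omega(n)$ modulo $\Omega(a)+2$, where $\Omega$ counts prime factors with multiplicity. Otherwise \eqref{eq:local} fails at some $\ell$. For $p\neq\ell$, both $v_\ell(ap+b)$ and $v_\ell(ap+b-1)$ are then at most $v_\ell(a)$. Thus there exists $V$ such that no element of $R_{a,b}\setminus\{1\}$ is congruent to $0$ or $1$ modulo $\ell^V$. The homomorphism
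\begin{align*}
 \ell^rn\longmapsto(r\bmod V,\ n\bmod\ell^V)\qquad(\ell\nmid n)
\end{align*}
has the required property.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix an admissible pair $(a,b)$ and $k\in\N$, and put
\begin{align*}
 s_0:=4k(k+1)+32,\qquad D:=100s_0,\qquad C_0:=16^{s_0}+2s_0+1.
\end{align*}
Let $J,M\geq2$ be integers to be chosen. All asymptotic notation refers to $X\to\infty$ with every other parameter fixed, and is uniform in the monomials and sign functions introduced below. Put
\begin{align*}
 L:=\log X,\qquad w:=\log L,\qquad W:=\prod_{\ell\leq w}\ell\leq L^2,\qquad z:=\exp(L^{1/2}).
\end{align*}
An event is \textit{negligible} if its probability is $O_A(L^{-A})$ for every $A$.

We first fix a residue class. Let $Q$ be the product of $\ell^{v_\ell(a)+1}$ over the finitely many primes with $v_\ell(a)\neq v_\ell(b)$. For large $X$, define $e$ modulo $aW$ by
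\begin{align*}
 e\equiv1\Mod Q,\qquad e\equiv0\Mod{aW/Q}.
\end{align*}
This class is preserved under multiplication by any integer congruent to $1$ modulo $Q$. By \eqref{eq:local}, if $m\equiv e\Mod{aW}$, then
\begin{align*}
 m^\flat:=(m-b)/a
\end{align*}
is an integer coprime to $W$.

Our integers are products of independent random factors. Put
\begin{align*}
 X_j:=X^{(2J)^{j-1}},\qquad \Theta:=3(2J)^{k-1},\qquad c:=4\Theta.
\end{align*}

\begin{definition}[Blocks]
A \textit{block} is a random variable of one of the following $k+M+1$ \textit{types}.
\begin{enumerate}[(i)]
\item A \textit{large block of level $j$}, where $1\leq j\leq k$, is uniformly distributed on the integers $u\in(X_j,2X_j]$ with $u\equiv e\Mod{aW}$.
\item A \textit{band prime of index $i$}, where $1\leq i\leq M$, is chosen with probability proportional to $1/p$ from
\begin{align*}
 \mathcal B_i:=\{p\equiv1\Mod Q:\Theta(8c)^{i-1}L^{1/8}<\log p\leq2\Theta(8c)^{i-1}L^{1/8}\}.
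\end{align*}
\item A \textit{filler} is chosen with probability proportional to $1/p$ from the primes $p\equiv1\Mod Q$ with $L^{1/16}<\log p\leq L^{1/8}$.
\end{enumerate}
We take an unlimited supply of blocks of each type, all mutually independent.
\end{definition}

By Mertens' theorem in progressions, the normalizing sums in (ii) and (iii) are asymptotic to $(\log2)/\varphi(Q)$ and $(\log L)/(16\varphi(Q))$, respectively.

We use the same letter for a finite set of blocks and for the product of its members. Disjoint unions are therefore written as products. A \textit{copy} of a set of blocks is a set with the same number of blocks of each type.

\begin{definition}[Monomial]
A \textit{monomial} is a set of blocks containing at most $J$ large blocks, at most $JM^2$ band primes, and at most $J\log L$ fillers, in which there is exactly one large block of maximal level. This block is the \textit{head}, and its level is the \textit{level} of the monomial. Two monomials are \textit{distinct} if they are different as sets of blocks.
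\end{definition}

A monomial $m$ of level $j$ always satisfies $X_j<m\leq2X_j^2$ and $m\equiv e\Mod{aW}$. Fix a smooth function $\chi:\R\to\R$ supported in $[-1,1]$, with $\chi(0)\geq1/2$ and $\int_0^\infty\chi'(x)^2\,dx=1$. Put $Y_j:=X_j^{1/(8s_0)}$, and define
\begin{gather*}
 G(m):=\frac{\varphi(W)}W\Lambda'(m^\flat),\qquad F(m):=G(m)-1,\qquad
 \sigma(m):=\frac{\varphi(W)}W\Lambda_z(m^\flat),\\
 \nu(m):=\frac{\varphi(W)}W\log Y_j\biggl(\sum_{d\mid m^\flat}\boldsymbol\mu(d)\chi\Bigl(\frac{\log d}{\log Y_j}\Bigr)\biggr)^2.
\end{gather*}
Since $Y_j<m^\flat\leq X_j^3$, we have
\begin{align}\label{eq:major}
 0\leq G\leq D\nu,\qquad |F|\leq D\nu+1.
\end{align}
It is essential that $D$ does not depend on $J$ or $M$. The first proposition is a sieve estimate.

\begin{proposition}\label{prop:sieve}
Let $m_1,\ldots,m_s$ be monomials, and let $\mathcal W$ denote either $\prod_r\nu(m_r)$ or $\prod_r\sigma(m_r)$.
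\begin{enumerate}[{\normalfont(i)}]
\item If $s\leq2s_0$, then $\E\,\mathcal W\leq L^{C_0}$. If moreover the monomials have a common head $u$, then always $\E_u\mathcal W\leq L^{C_0}$.
\item If $s\leq s_0$ and the monomials are distinct with a common head $u$, then $\E_u\mathcal W=1+o(1)$ uniformly outside a negligible event.
\item If $s\leq s_0$ and the monomials are distinct, then $\E\,\mathcal W=1+o(1)$.
\end{enumerate}
\end{proposition}

The second contains the information about primes.

\begin{proposition}\label{prop:box}
For every $\delta>0$, there exist positive integers $\rho_0=\rho_0(k,\delta)\geq2$ and $K=K(a,b,k,J)$ such that the following holds whenever $\rho\geq\rho_0$ is an integer and $M=K\rho^2$. Let $h,g,g',v,v'$ be disjoint sets of blocks, where $g'$ is a copy of $g$ and $v'$ is a copy of $v$. Suppose that
\begin{enumerate}[{\normalfont(a)}]
\item $hgv$ is a monomial whose head lies in $v$;
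\item $g$ contains a band prime of every index;
\item $v$ contains at least $\rho$ times as many blocks of each type as $hg$ does.
\end{enumerate}
Then
\begin{align*}
 \E\,F(hgv)F(hg'v)F(hgv')F(hg'v')\leq\delta+o(1).
\end{align*}
\end{proposition}

To deduce the theorem, we need the relative counting lemma. Let $H$ be a finite graph with a finite probability space $V_i$ at each vertex and a function $\nu_{ij}:V_i\times V_j\to[0,\infty)$ on each edge. Call $(\nu_{ij})$ an \textit{$\varepsilon$-majorant} if
\begin{align}\label{eq:lfc}
 \biggl|\E\prod_{(ij,r,r')\in\mathcal F}\nu_{ij}\bigl(y_i^{(r)},y_j^{(r')}\bigr)-1\biggr|\leq\varepsilon
\end{align}
for every $\mathcal F\subseteq E(H)\times\{0,1\}^2$, where the points $y_i^{(0)},y_i^{(1)}\in V_i$ are all independent.

\begin{lemma}[Conlon--Fox--Zhao]\label{lem:cfz}
For every $H$, $D\geq1$ and $\eta>0$, there exists $\varepsilon>0$ with the following property. If $(\nu_{ij})$ is an $\varepsilon$-majorant, and if $0\leq G_{ij}\leq D\nu_{ij}$ and $\|G_{ij}-1\|_\square\leq\varepsilon$ on every edge, then every $E'\subseteq E(H)$ satisfies
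\begin{align*}
 \biggl|\E\prod_{ij\in E'}G_{ij}(y_i,y_j)-1\biggr|\leq\eta.
\end{align*}
\end{lemma}

\begin{proof}
Apply the counting lemma \cite[Theorem~2.17]{CFZ} to each subgraph, comparing $G_{ij}/D$ with the constant $1/D$. That theorem is stated for uniform measures and with $o(1)$ in \eqref{eq:lfc}. General measures reduce to uniform ones by rational approximation and repetition of points. The version with a fixed $\varepsilon$ follows by considering a sequence of counterexamples.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose the parameters in the following order. Let $\varepsilon$ be given by Lemma~\ref{lem:cfz} for the complete graph on $\{0,\ldots,k\}$ and $\eta=1/2$. Put $\delta:=\varepsilon^4/(4(k+1)^2)$. Take $\rho\geq\rho_0(k,\delta)$ so large that $N:=6\rho$ satisfies
\begin{align}\label{eq:N}
 (D+1)^4(k+4)/N\leq\delta.
\end{align}
Finally, put $J:=2(k+C_0+2)N^{3k+1}$, and then $M:=K\rho^2$.

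A \textit{switch} is a set of $N$ blocks of one type. For a type $\theta$, put
\begin{align*}
 t_\theta:=\begin{cases}
 1&\text{for large blocks,}\\
 M&\text{for band primes,}\\
 \lceil(C_0+1)\log L\rceil&\text{for fillers.}
 \end{cases}
\end{align*}
At each vertex $j\in\{0,\ldots,k\}$, place $t_\theta N^{3j}$ switches of every type $\theta$, except for the large types of level at least $j$. If $j\geq1$, add one \textit{head switch} made of large blocks of level $j$. All switches are disjoint. In total we have used at most $J$ large blocks, $JM^2$ band primes, and $J\log L$ fillers.

A \textit{state} at $j$ selects one block from each switch at $j$. Let $V_j$ be the set of states with the uniform measure. The fillers ensure that
\begin{align}\label{eq:states}
 |V_j|\geq L^{C_0+1}.
\end{align}
For $y_j\in V_j$, let $x_j(y_j)$ be the product of the blocks selected by $y_j$ and of all blocks at the vertices $0,\ldots,j-1$. For $i<j$, the ratio
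\begin{align*}
 m(y_i,y_j):=x_j(y_j)/x_i(y_i)
\end{align*}
consists of the unselected blocks at $i$, all blocks strictly between $i$ and $j$, and the selected blocks at $j$. It is a monomial of level $j$, and as a set of blocks it determines $i$, $j$, $y_i$ and $y_j$. Define the random weights
\begin{align*}
 G_{ij}(y_i,y_j):=G(m(y_i,y_j)),\qquad \nu_{ij}(y_i,y_j):=\nu(m(y_i,y_j)).
\end{align*}
We show that some values of the blocks satisfy the hypotheses of Lemma~\ref{lem:cfz}.

Let $Z$ be one of the averages over states in \eqref{eq:lfc}. Then $Z^2$ is an average, over four states at each vertex, of a product of at most $4k(k+1)$ values of $\nu$. When the four states at each vertex are different, the monomials are distinct and Proposition~\ref{prop:sieve}(iii) applies. By \eqref{eq:states} and Proposition~\ref{prop:sieve}(i), the other choices contribute $O(1/L)$ to $\E Z^2$. Thus $\E Z^2=1+o(1)$, and likewise $\E Z=1+o(1)$. Chebyshev's inequality shows that $(\nu_{ij})$ is an $\varepsilon$-majorant with probability $1-o(1)$.

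Next fix $i<j$ and states $y_i,y_i'\in V_i$ and $y_j,y_j'\in V_j$. Regarding each state as its set of selected blocks, put
\begin{align*}
 g:=y_i'\setminus y_i,\qquad g':=y_i\setminus y_i',\qquad v:=y_j\setminus y_j',\qquad v':=y_j'\setminus y_j.
\end{align*}
Let $h$ consist of the blocks at $i$ selected by neither state, all blocks strictly between $i$ and $j$, and the blocks at $j$ selected by both states. The four monomials associated with these states are exactly $hgv$, $hg'v$, $hgv'$ and $hg'v'$. Moreover, $g'$ and $v'$ are copies of $g$ and $v$.

For random states, the two choices in each switch agree independently with probability $1/N$. Hence condition (a) of Proposition~\ref{prop:box} fails with probability $1/N$, and (b) fails with probability at most $MN^{-M}\leq1/N$.

For (c), consider a type $\theta$ present at $j$ other than that of the head, and put $n:=t_\theta N^{3j}$. The vertices before $j$ carry at most $2n/N^2\leq n/N$ blocks of this type. By Chebyshev's inequality, outside a set of probability $N/n$, the two states agree in at most $2n/N$ of the $n$ switches of type $\theta$ at $j$. In that case, $hg$ has at most $3n/N=n/(2\rho)$ blocks of type $\theta$, while $v$ has at least $n/2$. Under (a), no other type occurs in $hg$. The sum of $N/n$ over the types is at most $(k+2)/N^2$.

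Consequently, conditions (a)--(c) hold for all but a proportion $(k+4)/N$ of the quadruples of states. For an exceptional quadruple with $y_i\neq y_i'$ and $y_j\neq y_j'$, the expected product of the four values of $F$ is at most $(D+1)^4+o(1)$, by \eqref{eq:major} and Proposition~\ref{prop:sieve}(iii). Quadruples with a repeated state contribute $O(1/L)$, as before. Proposition~\ref{prop:box}, together with \eqref{eq:box} and \eqref{eq:N}, now gives
\begin{align*}
 \E\|G_{ij}-1\|_\square^4\leq2\delta+o(1).
\end{align*}
By Markov's inequality, all these cut norms are at most $\varepsilon$ with probability at least $3/4-o(1)$.

For large $X$, we may therefore fix values of the blocks to which Lemma~\ref{lem:cfz} applies. It gives
\begin{align*}
 \E_{y_0,\ldots,y_k}\prod_{i<j}G_{ij}(y_i,y_j)\geq\frac12.
\end{align*}
For some states $y_0,\ldots,y_k$, every $m(y_i,y_j)^\flat$ is thus prime, and the integers $x_j:=x_j(y_j)$ satisfy $x_j/x_i\in R_{a,b}$. The ratios exceed $X$. They are distinct because $x_j/x_i\in(X_j,2X_j^2]$ and these intervals are disjoint.
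\end{proof}

\section{Proof of Proposition~\ref{prop:sieve}}\label{sec:sieve}

Suppose first that the monomials have a common head $u$ of level $j$, and write $m_r=c_ru$. Once the other blocks are fixed, these are linear forms in $u$ with large coefficients. Call a prime $\ell>w$ \textit{bad} if it divides
\begin{align*}
 \Delta:=\prod_rc_r\prod_{r<r'}(c_r-c_{r'}).
\end{align*}
The choice $w=\log L$ makes the bad primes harmless outside a negligible event.

\begin{lemma}\label{lem:bad}
If the monomials are distinct, then outside a negligible event we have
\begin{align*}
 \sum_{\ell\ \mathrm{bad}}\frac1\ell\ll\frac1{\sqrt{\log w}}.
\end{align*}
\end{lemma}

\begin{proof}
A prime $\ell\in(w,L^2]$ divides no band prime and no filler. If it is bad, then one of $O(1)$ alternatives holds. Either $\ell$ divides a specified large block in some $c_r$, or $c_r\equiv c_{r'}\not\equiv0\Mod\ell$ for a specified pair $r\neq r'$. In the second case, specify a block belonging to exactly one of $c_r$ and $c_{r'}$. In both cases, after the other blocks are fixed, the alternative confines the specified block to at most one class modulo $\ell$.

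Put $n:=\lceil w/\sqrt{\log w}\rceil$. A product $d$ of $n$ different primes from $(w,L^2]$ is coprime to $aW$ and at most $\exp(2w^2)$. Any block lies in a given class modulo $d$ with probability $O(1/\varphi(d))$. This is immediate for large blocks, and follows from the Brun--Titchmarsh inequality and partial summation for the others. Hence the probability that one alternative holds for $n$ different primes is
\begin{align*}
 \ll\frac1{n!}\biggl(\sum_{\ell\leq L^2}\frac1{\ell-1}\biggr)^n
 \leq\Bigl(\frac{O(\log w)}n\Bigr)^n=L^{-(1+o(1))\sqrt{\log w}}.
\end{align*}
Outside a negligible event, there are thus $O(n)$ bad primes up to $L^2$. In particular, $\Delta\neq0$. Since $\log|\Delta|\ll L$, there are $O(L)$ bad primes in total. Their reciprocals have sum $O(n/w+1/L)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sieve}]
We continue with a common head and write $Y:=Y_j$. Only primes $\ell>w$ can divide $m_r^\flat$, and these do not divide $ab$. The condition $\ell\mid m_r^\flat$ is then $c_ru\equiv b\Mod\ell$, which has at most one solution. For squarefree $d_r,d_r'\leq Y$, the conditions $d_r,d_r'\mid m_r^\flat$ therefore confine $u$ to at most one class modulo the least common multiple of all the $d_r,d_r'$. For $s\leq2s_0$, this modulus is at most $X_j^{1/2}$, and so
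\begin{align*}
 \E_u\prod_r\nu(m_r)\ll L^s\prod_{\ell\leq Y}\Bigl(1+\frac{4^s}\ell\Bigr)\ll L^{4^s+s}.
\end{align*}
Since $\sigma\ll L$, this proves the conditional bound in (i).

For (ii), we may assume the conclusion of Lemma~\ref{lem:bad}. Let $\varrho_\ell\leq s$ be the number of classes $u$ modulo $\ell$ for which $\ell\mid\prod_r(c_ru-b)$. It equals $s$ unless $\ell$ is bad. As $\log X_j/\log z\to\infty$, the fundamental lemma of the sieve \cite[Chapter~6]{FI} gives
\begin{align*}
 \E_u\prod_r\sigma(m_r)=(1+o(1))\prod_{w<\ell\leq z}\Bigl(1-\frac{\varrho_\ell}\ell\Bigr)\Bigl(1-\frac1\ell\Bigr)^{-s}=1+o(1).
\end{align*}

For $\nu$, we use the Goldston--Y\i ld\i r\i m computation in the form of \cite[Appendix~D]{GT}. Write
\begin{align*}
 \chi(x)=\int_\R\phi(t)\exp(-(1+it)x)\,dt
\end{align*}
with $\phi$ rapidly decreasing, and put $\omega_r:=(1+it_r)/\log Y$ and $\omega_r':=(1+it_r')/\log Y$. Expand the squares and replace the probability of each residue class by the reciprocal of its modulus. The total error is $O(L^sY^{2s}W/X_j)=o(1)$. Thus
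\begin{align*}
 \E_u\prod_r\nu(m_r)=\Bigl(\frac{\varphi(W)}W\log Y\Bigr)^s\int_{\R^{2s}}\prod_{\ell>w}\mathcal E_\ell\prod_r\phi(t_r)\phi(t_r')\,dt_r\,dt_r'+o(1),
\end{align*}
where $\mathcal E_\ell=1+O(1/\ell)$ for bad $\ell$, and otherwise
\begin{align*}
 \mathcal E_\ell=1-\frac1\ell\sum_r\bigl(\ell^{-\omega_r}+\ell^{-\omega_r'}-\ell^{-\omega_r-\omega_r'}\bigr).
\end{align*}
Let $\zeta_w$ be the Riemann zeta function with its Euler factors at $\ell\leq w$ removed. Comparing factors gives, uniformly in the $t_r$ and $t_r'$,
\begin{align*}
 \prod_{\ell>w}\mathcal E_\ell=(1+o(1))\prod_r\frac{\zeta_w(1+\omega_r+\omega_r')}{\zeta_w(1+\omega_r)\zeta_w(1+\omega_r')}.
\end{align*}
This is $O(L^{3s})$, so we may restrict the integral to $|t_r|,|t_r'|\leq L^{1/2}$. For $\omega\ll L^{-1/2}$, we have $\zeta_w(1+\omega)=(1+o(1))\varphi(W)/(W\omega)$. The expectation is therefore, up to $o(1)$, the $s$-th power of
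\begin{align*}
 \iint\frac{(1+it)(1+it')}{2+it+it'}\phi(t)\phi(t')\,dt\,dt'=\int_0^\infty\chi'(x)^2\,dx=1.
\end{align*}
This proves (ii).

For general monomials, choose a head $u$ of maximal level. Any of the monomials that contains $u$ has $u$ as its head. We may therefore integrate over $u$ first and continue with the remaining monomials. Iterating the conditional bound gives $\E\,\mathcal W\ll L^{4^s+s}$, which completes (i). For (iii), we apply (ii) at each stage. The negligible event contributes $o(1)$, by the Cauchy--Schwarz inequality and (i).
\end{proof}

\section{Proof of Proposition~\ref{prop:box}}\label{sec:box}

The main point is the following bilinear estimate, in which the test functions may depend on $h$. For fixed values of the blocks in $h$, let $F_h$ denote $F(hgv)$ as a function of the two tuples $g$ and $v$.

\begin{proposition}\label{prop:cut}
There exists $K=K(a,b,k,J)$ such that, if $M=K\rho^2$ with an integer $\rho\geq2$ and $h,g,v$ satisfy {\normalfont(a)--(c)}, then
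\begin{align*}
 \E_h\|F_h\|_\square^2\leq\frac{2(D+1)^2}{\sqrt\rho}+o(1).
\end{align*}
\end{proposition}

We first derive Proposition~\ref{prop:box} from this estimate. Let $\varepsilon$ be given by Lemma~\ref{lem:cfz} for the four-cycle and $\eta=\delta/32$. Place the spaces of values of $g$ and $v$ alternately at its vertices, with the weights $G(hgv)$ and $\nu(hgv)$ on every edge. The first and second moments in $h$ of each average in \eqref{eq:lfc} involve at most $32$ distinct monomials. By Proposition~\ref{prop:sieve}(iii), these moments are $1+o(1)$. Hence the hypotheses of Lemma~\ref{lem:cfz} hold outside a set of $h$ of probability at most $2(D+1)^2\varepsilon^{-2}\rho^{-1/2}+o(1)$.

When they hold, expanding $F=G-1$ shows that the conditional expectation of the fourfold product is at most $16\eta=\delta/2$. In all cases, this conditional expectation has $L^2$ norm at most $(D+1)^4+o(1)$, by \eqref{eq:major} and Proposition~\ref{prop:sieve}(iii). The exceptional $h$ thus contribute at most $2(D+1)^5\varepsilon^{-1}\rho^{-1/4}+o(1)$. This is at most $\delta/2+o(1)$ once $\rho\geq\rho_0(k,\delta)$, as required.

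It remains to prove Proposition~\ref{prop:cut}. We use the following result.

\begin{lemma}[Hughes]\label{lem:hughes}
Fix $c\geq2$ and $A>0$. For large $x$, put $w_i:=(8c)^{i-1}(\log x)^{1/8}$ and
\begin{align*}
 \mathcal P_i(x):=\{p:w_i<\log p\leq cw_i\}
\end{align*}
for those $i\geq1$ with $cw_i\leq(\log x)^{1/4}$. There exist $K$ and $B$ such that the following holds for all fixed $a\geq1$ and $b\neq0$. Let $T$ be a set of $K$ such indices, let $|\xi(p)|\leq1$ and $|\gamma(h)|\leq1$, and put
\begin{align*}
 \mathfrak F(m):=\sum_{\substack{m=h\prod_{i\in T}p_i\\p_i\in\mathcal P_i(x)}}\gamma(h)\prod_{i\in T}\xi(p_i).
\end{align*}
Then, uniformly in $T$, $\xi$, $\gamma$ and $(\log x)^B\leq z\leq\exp((\log x)^{7/8})$, we have
\begin{align*}
 \sum_{x<n\leq2x}(\Lambda(n)-\Lambda_z(n))\,\mathfrak F(an+b)\ll\frac x{(\log x)^A}.
\end{align*}
\end{lemma}

\begin{proof}
This is the second estimate in \cite[equation~(2.2)]{Hug}, with $\vartheta=1/4$ and $\kappa=1/8$. For $a=1$, it is \cite[Theorem~12]{Hug}.
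\end{proof}

Let $m$ be a monomial with distinguished band primes $p_1,\ldots,p_M$, one of each index, and let $\xi_i:\mathcal B_i\to\{\pm1\}$. On real functions $\Phi$ of the blocks of $m$, define
\begin{align*}
 P_i\Phi:=\xi_i(p_i)\,\E_{p_i}\bigl(\xi_i(p_i)\Phi\bigr),\qquad P_T:=\prod_{i\in T}P_i.
\end{align*}
The $P_i$ are commuting orthogonal projections, and they are contractions on every $L^r$ with $1\leq r\leq\infty$. In the next two lemmas, we write $F$ for $F(m)$, and similarly for $G$, $\sigma$ and $\nu$.

\begin{lemma}\label{lem:many}
There exists $K=K(a,b,k,J)$, independent of $M$, such that $\|P_TF\|_1=o(1)$ whenever $|T|=K$.
\end{lemma}

\begin{proof}
Write $F=(G-\sigma)+(\sigma-1)$. Take $i\in T$, and form $m'$ from $m$ by replacing $p_i$ with a new block $p_i'$ of the same type. Integrating over the head first, Proposition~\ref{prop:sieve}(i) and (ii) give
\begin{align*}
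 \|P_T(\sigma-1)\|_1^2\leq\|P_i(\sigma-1)\|_2^2=\E\,\xi_i(p_i)\xi_i(p_i')(\sigma(m)-1)(\sigma(m')-1)=o(1).
\end{align*}

For the other term, let $\pi(n)$ be the probability that $m/\prod_{i\in T}p_i$ equals $n$. A large block takes a given value $n$ with probability $O(W/n)$. For a product of at most $JM^2$ band primes, the probability is $O(1/n)$. For a product of $r\leq J\log L$ fillers with normalizing sum $V$, it is at most
\begin{align*}
 \frac{r!}{V^rn}\leq\frac{(17J\varphi(Q))^{J\log L}}n.
\end{align*}
Thus, for large $X$, we have
\begin{align*}
 \pi(n)\leq L^{C_1}\frac{\tau_{J+2}(n)}n
\end{align*}
with $C_1$ depending only on $a$, $b$ and $J$. Put $C_2:=C_1+(J+2)^2+2$. The values with $\tau_{J+2}(n)>L^{C_2}$ have total probability at most
\begin{align*}
 L^{C_1-C_2}\sum_{n\leq X^\Theta}\frac{\tau_{J+2}(n)^2}n\ll L^{-2}.
\end{align*}
Since $G-\sigma\ll L$, we may discard them.

The quantity $|P_T(G-\sigma)|$ depends only on the value $n$ of $m/\prod_{i\in T}p_i$. For the values that remain, put $\gamma(n):=\pm L^{-C_1-C_2}n\pi(n)$, with the sign chosen to remove the absolute value. Put $\gamma(n):=0$ otherwise. Let $\xi$ equal $\xi_i$ on $\mathcal B_i$ and vanish at all other primes. Our choice $c=4\Theta$ ensures that
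\begin{align*}
 \mathcal B_i\subseteq\mathcal P_i(x)\qquad(1\leq i\leq M,\ X^{1/2}\leq x\leq X^\Theta).
\end{align*}
Hence these coefficients define the same function $\mathfrak F$ for all such $x$. Since the band primes have probabilities proportional to $1/p$, we obtain
\begin{align*}
 \|P_T(G-\sigma)\|_1\ll L^{C_1+C_2}\biggl|\sum_n(\Lambda'(n)-\Lambda_z(n))\frac{\mathfrak F(an+b)}{an+b}\biggr|+o(1).
\end{align*}
The sum is supported on $X^{2/3}<n\leq X^\Theta$. By the divisor bound, replacing $\Lambda'$ with $\Lambda$ changes it by $O(X^{-1/4})$.

Take $K$ from Lemma~\ref{lem:hughes} with $A:=C_1+C_2+2$. Summing that lemma over dyadic intervals gives
\begin{align*}
 \sum_{n\leq y}(\Lambda(n)-\Lambda_z(n))\,\mathfrak F(an+b)\ll yL^{-A}\qquad(y\leq X^\Theta).
\end{align*}
Partial summation now shows that $\|P_T(G-\sigma)\|_1=o(1)$.
\end{proof}

Lemma~\ref{lem:many} requires an average over $K$ primes. Because it holds for every choice of $K$ bands out of $M$, we can pass to a single prime.

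\begin{lemma}\label{lem:one}
Let $M\geq\max(K,2)$. There exists $i\leq M$ such that
\begin{align*}
 \sup_{\xi:\mathcal B_i\to[-1,1]}\E\bigl|\E_{p_i}\xi(p_i)F\bigr|^2\leq(D+1)^2(K/M)^{1/4}+o(1).
\end{align*}
\end{lemma}

\begin{proof}
By convexity, each supremum is attained at a function $\xi_i$ with values $\pm1$. With these choices, it equals $\|P_iF\|_2^2$. Put $\psi_i:=\sgn(P_iF)$. Then $P_i\psi_i=\psi_i$ and $\E F\psi_i=\|P_iF\|_1$. For $S\subseteq\{1,\ldots,M\}$, define
\begin{align*}
 \Pi_S:=\prod_{i\in S}P_i\prod_{i\notin S}(1-P_i).
\end{align*}
These are mutually orthogonal projections with sum $1$, and each has norm at most $2^M$ on $L^\infty$. If $S$ contains a set $T$ of size $K$, then Lemma~\ref{lem:many} gives
\begin{align*}
 |\E F\,\Pi_S\psi_i|\leq2^M\|P_TF\|_1=o(1).
\end{align*}
Consequently, we have
\begin{align}\label{eq:sum}
 \sum_{i\leq M}\|P_iF\|_1=\E F\psi+o(1),\qquad\text{where}\qquad\psi:=\sum_{i\leq M}\sum_{|S|<K}\Pi_S\psi_i.
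\end{align}
Since $\Pi_S\psi_i=0$ unless $i\in S$, orthogonality and the Cauchy--Schwarz inequality give
\begin{align*}
 \|\psi\|_2^2=\sum_{|S|<K}\Bigl\|\sum_{i\in S}\Pi_S\psi_i\Bigr\|_2^2\leq K\sum_{i\leq M}\|\psi_i\|_2^2\leq KM.
\end{align*}

As $F$ is not bounded in $L^2$, we need the same estimate with the weight $\nu$. The $i$-th summand of $\psi$ is fixed by $P_i$. It therefore has the form $\xi_i(p_i)\beta_i$, where $|\beta_i|\leq4^M$ and $\beta_i$ does not depend on $p_i$. For $i\neq j$, the corresponding term of $\psi^2$ is
\begin{align*}
 (\xi_j(p_j)\beta_i)\cdot(\xi_i(p_i)\beta_j).
\end{align*}
Its first factor is free of $p_i$ and its second is free of $p_j$. A diagonal term $\beta_i^2$ has the same shape, with any $j\neq i$ and second factor $1$. Apply \eqref{eq:box} in the variables $p_i,p_j$, and then H\"older's inequality in the other blocks. This bounds the fourth power of the correlation of such a term with $\nu-1$ by $O(\E\prod_{r=1}^4(\nu(m_r)-1))$, where $m_1,\ldots,m_4$ are distinct monomials. By Proposition~\ref{prop:sieve}(iii), this is $o(1)$. Hence $\E\,\nu\psi^2\leq KM+o(1)$.

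It follows from \eqref{eq:major} that
\begin{align*}
 \E F\psi\leq D(\E\,\nu)^{1/2}(\E\,\nu\psi^2)^{1/2}+\|\psi\|_2\leq(D+1)\sqrt{KM}+o(1).
\end{align*}
By \eqref{eq:sum}, some $i$ satisfies $\|P_iF\|_1\leq(D+1)\sqrt{K/M}+o(1)$. Using three independent copies of $p_i$, we also obtain $\|P_iF\|_3^3\leq(D+1)^3+o(1)$ from \eqref{eq:major} and Proposition~\ref{prop:sieve}(iii). The inequality $\|\Phi\|_2^2\leq\|\Phi\|_1^{1/2}\|\Phi\|_3^{3/2}$ completes the proof.
\end{proof}

The last step is to let the coefficient of this prime depend on $h$ and on the rest of $g$. Condition (c) allows us to exchange those blocks with many different parts of $v$.

\begin{proof}[Proof of Proposition~\ref{prop:cut}]
By (b), we may apply Lemma~\ref{lem:one} to $m=hgv$ with the distinguished primes in $g$. Let $p$ be the band prime that it provides, and write $hg=h_0p$. Let $p'$ be a new block of the same type, and put
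\begin{align*}
 \mathcal C(h_0;p,p'):=\E_v\,F(h_0pv)F(h_0p'v),\qquad \mathcal C(p,p'):=\E_{h_0}\,\mathcal C(h_0;p,p').
\end{align*}
Since $M=K\rho^2$, every function $\xi$ with values in $[-1,1]$ satisfies
\begin{align*}
 \E_{p,p'}\,\xi(p)\xi(p')\,\mathcal C(p,p')\leq\frac{(D+1)^2}{\sqrt\rho}+o(1),
\end{align*}
uniformly in $\xi$.

For each value of $h$, choose functions $\alpha(g)$ and $\beta(v)$ attaining $\|F_h\|_\square$. Regard the resulting $\alpha$ as a function $\alpha_{h_0}(p)$. By the Cauchy--Schwarz inequality, we have
\begin{align}
 \E_h\|F_h\|_\square^2&\leq\E_{h_0,v}\bigl|\E_p\,\alpha_{h_0}(p)F(h_0pv)\bigr|^2\notag\\
 &=\E\,\alpha_{h_0}(p)\alpha_{h_0}(p')\,\mathcal C(h_0;p,p')\notag\\
 &\leq\frac{(D+1)^2}{\sqrt\rho}+\E\,|\mathcal C(h_0;p,p')-\mathcal C(p,p')|+o(1).\label{eq:split}
\end{align}

Let $\epsilon(h_0;p,p')$ be the sign of the difference in \eqref{eq:split}, and put $\Psi:=\epsilon-\E_{h_0}\epsilon$. For fixed $p,p'$, this function has mean zero and variance at most one, and $|\Psi|\leq2$. The last expectation in \eqref{eq:split} equals
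\begin{align}\label{eq:exchange}
 \E\,\Psi(h_0;p,p')F(h_0pv)F(h_0p'v).
\end{align}
By (c), the set $v$ contains disjoint copies $h_1,\ldots,h_\rho$ of $h_0$. None of them contains the head, since its type does not occur in $h_0$. Exchanging the blocks of $h_0$ with those of $h_r$ preserves the joint distribution of all blocks, and leaves the integers $h_0pv$ and $h_0p'v$ unchanged. We may therefore replace $\Psi(h_0;p,p')$ in \eqref{eq:exchange} by
\begin{align*}
 \overline\Psi:=\frac1\rho\sum_{r=1}^\rho\Psi(h_r;p,p').
\end{align*}
The summands are independent given $p,p'$, so $\E\,\overline\Psi^2\leq1/\rho$. Moreover, $\overline\Psi$ is bounded and does not depend on the head. Using \eqref{eq:major} and integrating over the head by Proposition~\ref{prop:sieve}(i) and (ii), we bound \eqref{eq:exchange} by
\begin{align*}
 (D+1)^2\,\E|\overline\Psi|+o(1)\leq\frac{(D+1)^2}{\sqrt\rho}+o(1).
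\end{align*}
Substituting this into \eqref{eq:split} proves the proposition.
\end{proof}

\section{Limitations and future directions}

Theorem~\ref{thm:main} places the products of consecutive terms of $n_1,\ldots,n_k$ in the shifted primes. We do not obtain all finite products, nor monochromatic progressions $x,xn,xn^2$ with $n+1$ prime. Neither conclusion follows from the presence of difference sets alone. To see this, let $\ell_1<\ell_2<\cdots$ be the primes, and put
\begin{align*}
 q(n):=\sum_{i\geq1}\bigl(v_{\ell_i}(n)^2+v_{\ell_i}(n)v_{\ell_{i+1}}(n)\bigr),\qquad R:=\{n\in\N:q(n)\text{ is odd}\}.
\end{align*}
Every product $\ell_i\cdots\ell_j$ lies in $R$, so $R$ contains difference sets of all orders. However, the values of $q$ at the seven non-empty products of three integers have even sum, so these products cannot all lie in $R$. Also, we have $q(x)-2q(xn)+q(xn^2)=2q(n)$. Coloring by $q$ modulo $4$ therefore leaves no monochromatic progression with ratio in $R$.

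For multiple recurrence, one must exclude correlations between the shifted primes and such polynomial functions of the exponents. Our argument gives no control over these correlations. It also does not address Piatetski--Shapiro sets with larger exponents, since it relies on a sieve majorant and on density losses of only a power of the logarithm. Finally, the constants in Lemma~\ref{lem:hughes} are ineffective, and we obtain no explicit bound for the integers in Theorem~\ref{thm:main}.

\end{document}
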